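# Brieskorn Modules and Hermitian Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the spectrum at infinity of an arbitrary polynomial is the spectrum of a Hermitian matrix whose diagonal blocks have as eigenvalues the spectra of the vanishing cycles at the atypical values. No condition is imposed on the singularities, either in the affine space or at infinity. The same holds for a deformation of an isolated hypersurface singularity. So the spectra on different fibers are tied together by the full system of Horn inequalities. The proof also bounds the number of critical values from below. A Morse polynomial of degree $d>2n$ in $n$ variables with nonsingular leading form has at least $n+1$ critical values, and this is sharp. A nodal fibration of a projective $n$-fold over $\mathbb P^1$ has at least $n+2$ singular fibers if a smooth fiber carries a holomorphic $(n-1)$-form which does not extend. For $n=2$ this is a theorem of Beauville.

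## Introduction

Let $f:X=\mathbb A^n\to S=\mathbb A^1$ be a nonconstant complex polynomial with fibers $X_c$. Fix an integer $i$, and let $M$ be the reduced Gauss–Manin system of $f$ in degree $i$, see [6]. It underlies a mixed Hodge module on $S$, and its rank $m$ is the dimension of $\tilde H^{n-1+i}(X_t,\mathbb C)$ for general $t$.

Two kinds of spectra are attached to $M$. For $c\in S$, the spectrum $\mathrm{Sp}_c$ records the Hodge numbers and monodromy eigenvalues of the vanishing cycles at $c$, including those at infinity. (See [12] for recent work on these Hodge structures.) The spectrum at infinity $\mathrm{Sp}_\infty$ does the same for the limit of $\tilde H^{n-1+i}(X_t,\mathbb C)$ as $t\to\infty$. The definitions are in (1.5–7). If $m_c$ is the cardinality of $\mathrm{Sp}_c$, then $\sum_c m_c=m$. When $f$ is tame, only $i=0$ matters. Then $\mathrm{Sp}_c$ is the union of the spectra of the critical points on $X_c$, and $\mathrm{Sp}_\infty$ is the spectrum of the algebraic Brieskorn module [15].

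Dimca and Saito [6] compared this module with the local Brieskorn lattices. They deduced a formula for the determinant of periods, which involves the sums of the exponents. For individual exponents there are the semicontinuity theorems of Varchenko [26] and Steenbrink [23], with a version at infinity by Némethi and Sabbah [13]. These constrain one fiber at a time. Our main result relates all the fibers at once.

**0.1. Theorem.** *For any polynomial $f$ and any $i$, there is a Hermitian $m\times m$ matrix, divided into blocks indexed by the $c$ with $m_c\ne0$, such that its eigenvalues are $\mathrm{Sp}_\infty$ and the eigenvalues of its $c$-th diagonal block are $\mathrm{Sp}_c$.*

We prove this for every mixed Hodge module on the affine line. The local counterpart is as follows.

**0.2. Theorem.** *Let $f_s$ be a holomorphic one-parameter deformation of a germ $f_0:(\mathbb C^n,0)\to(\mathbb C,0)$ with an isolated critical point. For small $s\neq0$, let $\mathrm{Sp}_c$ be the union of the spectra of the critical points of $f_s$ near $0$ with critical value $c$. Then there is a Hermitian matrix whose eigenvalues are the spectrum of $f_0$ and whose diagonal blocks have the eigenvalues $\mathrm{Sp}_c$.*

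The existence of such a matrix is equivalent to a system of linear inequalities of Horn type, governed by the Littlewood–Richardson rule [10], [11]. We list the simplest ones. In either theorem, let $\alpha_1\le\dots\le\alpha_m$ be the eigenvalues of the matrix, and let $\beta_{c,1}\le\dots\le\beta_{c,m_c}$ be the elements of $\mathrm{Sp}_c$.

**0.3. Corollary.** (i) $\alpha_j\le\beta_{c,j}\le\alpha_{j+m-m_c}$.

(ii) $\sum_{c,j}\varphi(\beta_{c,j})\le\sum_j\varphi(\alpha_j)$ *for every convex function $\varphi$.*

(iii) *For distinct values $c_1,\dots,c_r$ we have*
$$\sum_{\nu=1}^r(\beta_{c_\nu,j_\nu}-\alpha_1)\ \ge\ \alpha_{j_1+\dots+j_r}-\alpha_1 .$$

In the situation of (0.2), assertion (i) is the classical semicontinuity on half-lines. Assertion (iii) does not follow from (ii) and the semicontinuity on unit intervals, see (4.5). We obtain only necessary conditions, and do not claim that data satisfying them come from a polynomial.

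The key step is Theorem (2.4). For tame $f$ it concerns the Jacobian module $E=\Omega^n/df\wedge\Omega^{n-1}$, which is the direct sum of its parts $E_c$ supported on the $X_c$. It says that, on any subspace $\bigoplus_c N_c$ with $N_c\subset E_c$, the sum of the exponents at infinity is at least the sum of the local exponents. Applied to the subspace spanned by the $f^j\omega$ for a single form $\omega$, it gives the next two theorems.

**0.4. Theorem.** *Let $f$ be a polynomial of degree $d\ge 2$ in $n$ variables. Assume that its leading form has an isolated singularity and that all its critical points are nondegenerate. Then $f$ has at least $n+1-2n/d$ distinct critical values. For $d>2n$, the smallest possible number of critical values is exactly $n+1$.*

For large $d$, Varchenko's bound [26] on the number of nodes of one fiber yields only a lower bound of order $\sqrt n$.

**0.5. Theorem.** *Let $X$ be a connected smooth projective variety of dimension $n\ge2$, and $f:X\to\mathbb P^1$ a morphism with only nondegenerate critical points. Assume that, for a smooth fiber $Y$ and some $p>q$ with $p+q=n-1$, the restriction $H^{p,q}(X)\to H^{p,q}(Y)$ is not surjective. Then $f$ has at least $p-q+3$ singular fibers. In particular, there are at least $n+2$ of them if $p_g(Y)>h^{n-1,0}(X)$.*

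*If $p-q\ge2$, it is enough to assume that the critical points are simple (of type $A$, $D$ or $E$).*

A fiber may contain any number of critical points. For $n=2$ we recover Beauville's bound of four singular fibers for a nontrivial semistable family of curves [1]. In higher dimensions, the bound of Viehweg and Zuo [27], which allows arbitrary singular fibers, is three. We do not know whether $n+2$ is attained for $n\ge3$.

The idea that a Hermitian operator should connect the two kinds of spectra goes back to Cecotti and Vafa [3]. Sabbah [17] proved that the eigenvalues of their operator tend to these spectra at the two ends of a rescaling. See also Boalch [2] for a relation between Stokes matrices and Kostant's convexity theorem. Our proof uses no metric. We take from [17] the Brieskorn lattice of a filtered module, and prove a weak form of (2.4), with a bounded error, from Saito's strictness theorem. The error is then removed by passing to tensor powers, as is usual in the theory of multifiltered vector spaces [7], [24].

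In Sect. 1 we define the Brieskorn module of a mixed Hodge module and its filtrations. Theorem (2.4) is proved in Sect. 2. We deduce (0.1–3) in Sect. 3, and (0.4–5) in Sect. 4.

*Convention.* Spectra and eigenvalues are counted with multiplicity. The spectrum of an isolated critical point in $n$ variables lies in $(0,n)$ and is symmetric about $n/2$. Tame means cohomologically tame in the sense of [15]. We use left $\mathcal D$-modules, and write $\partial=\partial_t$ and $\theta=\partial^{-1}$.

## 1. Brieskorn modules of mixed Hodge modules

**1.1.** Let $(\mathcal M,F)$ be the filtered $\mathcal D_S$-module underlying an algebraic mixed Hodge module on $S=\mathbb A^1$, and put $M=\Gamma(S,\mathcal M)$. Any shift of $F$ is allowed, since it amounts to a Tate twist.

For $c\in S$, let $V_c$ be the decreasing Kashiwara–Malgrange filtration, indexed so that $\partial(t-c)-a$ is nilpotent on $\mathrm{Gr}^a_{V_c}$. We write $V_c^aM$ for the sections whose germ at $c$ lies in $V^a_c$.

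Let $j:S\to\mathbb P^1$ be the inclusion. Let $V_a\subset j_*\mathcal M$ be the subsheaf of sections whose coordinates in a flat multivalued basis are $O(|t|^{a-1+\varepsilon})$ at $\infty$ for every $\varepsilon>0$. It equals $\mathcal M$ on $S$ and is a Deligne lattice near $\infty$. We have $\partial V_a\subset V_{a-1}$ and $V_{a+1}=V_a\otimes\mathcal O(\infty)$, and $\partial t-a$ is nilpotent on $\mathrm{Gr}^V_a$. In the coordinate $v=1/t$, the lattice $V_a$ is the step $V^{2-a}$ of the Kashiwara–Malgrange filtration. Put
$$F_kV_a=j_*F_k\mathcal M\cap V_a .$$
This is a coherent sheaf on $\mathbb P^1$.

We use the following properties of mixed Hodge modules [18], [19].

(1.1.1) At any point of a curve, $\partial:F_k\mathrm{Gr}_V^{a+1}\to F_{k+1}\mathrm{Gr}_V^a$ is bijective for $a<0$.

(1.1.2) If $j$ is the inclusion of the complement of a smooth divisor, the Hodge filtration of $j_*\mathcal M$ induces the filtration $j_*F_k\mathcal M\cap V^0$ on $V^0$.

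(1.1.3) The filtered direct image under a projective morphism is strict.

**1.2. Lemma.** *We have $H^1(\mathbb P^1,F_kV_a)=0$ for all $k$ and all $a\ge0$. If $\partial$ is bijective on $M$, then $\partial:\Gamma(F_{k-1}V_1)\to\Gamma(F_kV_0)$ is bijective.*

*Proof.* By (1.1.1–2), the complex $[\partial:F_{k-1}V_1\to F_kV_0]$ is quasi-isomorphic to a step of the Hodge filtration on the de Rham complex of $j_*\mathcal M$. By (1.1.3), its hypercohomology injects into the cohomology of $[\partial:M\to M]$. This gives the second assertion. Since the latter complex has only two terms, it also shows that
$$H^1(F_{k-1}V_1)\to H^1(F_kV_0)$$
is surjective. For $a\ge0$, the group $H^1(F_kV_a)$ is a quotient of $H^1(F_kV_0)$. As $F_k=0$ for $k\ll0$, the first assertion follows by induction on $k$. ∎

**1.3.** Let $G=\mathbb C[\partial,\partial^{-1}]\otimes_{\mathbb C[\partial]}M$. The kernel and cokernel of the natural map $\iota:M\to G$ are holonomic and $\partial$-torsion, so they are finite direct sums of copies of $\mathbb C[t]$. Hence $G$ is regular holonomic, and the filtrations $V_c^aG$ and $V_aG$ are defined. Following [17], the *Brieskorn module* of $M$ is the increasing union
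$$L=\bigcup_k\theta^k\iota(F_kM)\subset G .$$
It is stable under $\theta$, and also under $t$, because $t\theta^k=\theta^kt+k\theta^{k+1}$.

Choose $k$ so large that $\mathrm{Gr}^F_kM$ is finite dimensional and $\partial:\mathrm{Gr}^F_KM\to\mathrm{Gr}^F_{K+1}M$ is surjective for $K\ge k$. For $a\gg0$, the finite dimensional space $A=F_kM\cap V_aM$ maps onto $\mathrm{Gr}^F_kM$. Induction on $K\ge k$ gives
$$F_KM\cap V_aM=\sum_{0\le l\le K-k}\partial^lA. \tag{1.3.1}$$
Every element of $M$ is sent into $V_aM$ by a power of $\partial$. So $L=\mathbb C[\theta]\,\theta^k\iota(A)$. Thus $L$ is a free $\mathbb C[\theta]$-module of finite rank, and $L[\theta^{-1}]=G$. The argument for (1.3.1) also applies to $G$ with any good filtration. It shows that each $V_aG$ is a finite $\mathbb C[\partial]$-module.

Since $\partial$ is bijective on $G$ and injective on $\mathrm{Gr}^V_b$ for $b\neq1$, we have $\partial V_{a+1}G=V_aG$ for $a\ge0$. So we may define
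$$V^\infty_aG=\partial^lV_{a+l}G\qquad(l\in\mathbb Z,\ a+l\ge0).$$
This is an exhaustive, discretely indexed filtration by finite $\mathbb C[\partial]$-modules, and
$$\theta V^\infty_a=V^\infty_{a+1},\qquad tV^\infty_a\subset V^\infty_{a+1},\qquad \partial t-a\ \text{ is nilpotent on }\mathrm{Gr}_a. \tag{1.3.2}$$
These properties characterize it: it is the Kashiwara–Malgrange filtration of the Fourier transform at $\partial=0$. The lattices $L$ and $V^\infty_a$ glue to a vector bundle on a projective line, so $L\cap V^\infty_a=0$ for $a\ll0$.

**1.4.** Let $c\in S$. The map $\iota$ induces an isomorphism $M/V_c^1M\simeq G/V^1_cG$. For $a\le0$ the map $\partial:G/V_c^{a+1}\to G/V_c^a$ is bijective, so that $\partial V_c^{a+1}G=V_c^aG$. Define
$$\tilde V_c^aG=\theta^lV_c^{a-l}G\qquad(l\in\mathbb Z,\ a-l\le1).$$
Let $\hat G_c$ be the separated completion of $G$ for this filtration, and denote its filtration by $V$. This is the formal microlocalization of $M$ at $c$. It is a $\mathbb C((\theta))$-vector space of dimension $m_c=\sum_{0\le a<1}\dim\mathrm{Gr}^a_{V_c}M$. The $V^a$ are $\mathbb C[[\theta]]$-lattices, characterized by
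$$\theta V^a=V^{a+1},\qquad(t-c)V^a\subset V^{a+1},\qquad \partial(t-c)-a\ \text{ is nilpotent on }\mathrm{Gr}^a. \tag{1.4.1}$$
Let $\hat L_c$ be the closure of the image of $L$ in $\hat G_c$. The formal stationary phase theorem and the splitting lemma for $t$-stable lattices (see [16, Chapters II and V]) give
$$G\otimes_{\mathbb C[\theta]}\mathbb C[[\theta]]=\bigoplus_c\hat G_c,\qquad L\otimes_{\mathbb C[\theta]}\mathbb C[[\theta]]=\bigoplus_c\hat L_c .$$
This is the canonical decomposition of a formal connection by exponential factors.

**1.5.** Put $E=L/\theta L$ and $E_c=\hat L_c/\theta\hat L_c$. Then $E=\bigoplus_cE_c$ is the decomposition into generalized eigenspaces of $t$. Let $p_c:E\to E_c$ be the projections. The space $E$ inherits the increasing filtration $V^\infty$, and each $E_c$ inherits the decreasing filtration $V$. They satisfy
$$tV^\infty_aE\subset V^\infty_{a+1}E,\qquad (t-c)V^aE_c\subset V^{a+1}E_c. \tag{1.5.1}$$
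We define $\mathrm{Sp}_\infty(M)$ and $\mathrm{Sp}_c(M)$ to be the jumps of $V^\infty$ on $E$ and of $V$ on $E_c$. The following description is essentially known (see [14], [17], [21]). We include a proof to fix the indices.

**1.6. Proposition.** (i) *For $0\le a<1$ and $k\in\mathbb Z$, the space $\mathrm{Gr}_V^{a+k}\hat L_c$ is the image of $\theta^k\iota(F_kM\cap V^a_cM)$. The multiplicity of $a+k$ in $\mathrm{Sp}_c(M)$ is $\dim\mathrm{Gr}^F_k\mathrm{Gr}^a_{V_c}M$.*

(ii) *Assume that $\partial$ is bijective on $M$. For $0<a\le1$, the multiplicity of $a+k$ in $\mathrm{Sp}_\infty(M)$ is $\dim\mathrm{Gr}^F_k\mathrm{Gr}^V_a(j_*\mathcal M)$.*

*Proof.* (i) By density it suffices to consider elements of $L\cap\tilde V_c^{a+k}$. Such an element is $\theta^K\iota(s)$ with $K\ge k$ and $s\in F_KM\cap V_c^{a+k-K}M$. By (1.1.1), the class of $s$ belongs to $\partial^{K-k}F_k\mathrm{Gr}^a_{V_c}$. So $\theta^k$ identifies $F_k\mathrm{Gr}^a_{V_c}$ with $\mathrm{Gr}_V^{a+k}\hat L_c$. It also identifies $F_{k-1}\mathrm{Gr}^a_{V_c}$ with $\mathrm{Gr}_V^{a+k}(\theta\hat L_c)$, and (i) follows.

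(ii) Here $M=G$. Let $\theta^Ks\in V^\infty_{a+k}$ with $s\in F_KM$. If $K>k$, then $s\in V_0M$. By (1.2) we have $s=\partial s'$ with $s'\in F_{K-1}M$, so $K$ can be lowered. Therefore
$$L\cap V^\infty_{a+k}=\theta^k\,\Gamma(F_kV_a)\qquad(0<a\le1).$$
The vanishing in (1.2) now gives $\mathrm{Gr}_{a+k}L\simeq F_k\mathrm{Gr}^V_a(j_*\mathcal M)$, and we conclude as in (i). ∎

**1.7.** Suppose that $\mathcal M$ is a Gauss–Manin system of a function on a smooth variety of dimension $n$. We normalize $F$ so that $F_k$ gives $F^{n-1-k}$ on the cohomology of a general fiber.

For a polynomial, $\partial$ is bijective on the reduced Gauss–Manin systems, because $\mathbb C^n$ is contractible (see the exact sequence in the proof of [6, 1.3]). So (1.6) gives the spectra described in the introduction.

Suppose now that $f$ has isolated critical points and is tame or proper. Vanishing cycles commute with proper direct images [18], [19]. Hence, in degree $i=0$, the spectrum $\mathrm{Sp}_c$ is the union of the usual spectra of the critical points on $X_c$.

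## 2. Comparison of the filtrations

**2.1. Proposition.** *For every $c\in S$ and every integer $k$,*
$$E_c=p_c(V^\infty_kE)+V^kE_c .$$

*Proof.* Let $P_k\subset E_c$ be the image of $\theta^k\iota(F_kM)$. These subspaces increase with $k$. By (1.6)(i),
$$E_c=P_k+V^{k+1}E_c .$$
Multiplication by $t-c$ is a morphism $F_kV_0\to F_kV_1$. Its cokernel is supported at $c$, and equals $F_kM/(t-c)F_kM$. Its image is a quotient of $F_kV_0$, and so has no $H^1$ by (1.2). Hence
$$F_kM=\Gamma(F_kV_1)+(t-c)F_kM .$$
Now $\theta^k\iota\,\Gamma(F_kV_1)\subset L\cap V^\infty_{k+1}$. Also $\theta^k(t-c)\iota(s)\equiv(t-c)\theta^k\iota(s)$ modulo $\theta L$ for $s\in F_kM$. We obtain
$$E_c=p_c(V^\infty_{k+1}E)+(t-c)E_c+V^{k+1}E_c .$$
If the proposition holds for $k$, then by (1.5.1) the middle term is contained in the sum of the other two. So it holds for $k+1$. It is trivial for $k\ll0$. ∎

Let $\pi:\mathbb A^2\to S$ be the sum map. For two mixed Hodge modules, put $M_1*M_2=H^0\pi_*(M_1\boxtimes M_2)$. Compare the next lemma with [4].

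**2.2. Lemma.** *After a shift of its Hodge filtration, $M_1*M_2$ has the Brieskorn module $L_1\otimes_{\mathbb C[\theta]}L_2$, on which $t$ acts by $t\otimes1+1\otimes t$.*

*Proof.* Put $\mathcal N=\mathcal M_1\boxtimes\mathcal M_2$, and use the coordinates $t=t_1+t_2$ and $u=t_1$. Then $M_1*M_2$ is the cokernel of $\partial_u=\partial_{t_1}-\partial_{t_2}$, that is, $M_1\otimes_{\mathbb C[\partial]}M_2$. So $G=G_1\otimes_{\mathbb C[\theta]}G_2$, with the stated action of $t$.

Let $\bar{\mathcal N}$ be the direct image of $\mathcal N$ on $S\times\mathbb P^1$. Up to a shift, $F_k(M_1*M_2)$ is the image of the hypercohomology of
$$F_{k-1}\bar{\mathcal N}\to\Omega^1_{\mathbb P^1}\otimes F_k\bar{\mathcal N}.$$
Restricting to $\mathbb A^2$, we see that it is contained in the image of $\sum_{k_1+k_2=k}F_{k_1}M_1\otimes F_{k_2}M_2$. Hence $L\subset L_1\otimes L_2$.

Conversely, let $s_\nu\in F_{k_\nu}M_\nu$. Near the divisor $u=\infty$, the module $\bar{\mathcal N}$ is a regular meromorphic connection with no other pole. The flat coordinates of $\partial^Ks_1\boxtimes s_2$ are $O(|u|^{C-K})$, locally uniformly in $t$, with $C$ independent of $K$. By (1.1.2), for $K\gg0$ the form $du\otimes(\partial^Ks_1\boxtimes s_2)$ is a global section of $\Omega^1_{\mathbb P^1}\otimes F_{k_1+k_2+K}\bar{\mathcal N}$. Omitting $\iota$, we get
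$$\theta^{k_1}s_1\otimes\theta^{k_2}s_2=\theta^{k_1+k_2+K}(\partial^Ks_1\otimes s_2)\in L .\qquad∎$$

**2.3. Lemma.** *In the situation of (2.2), we have $E=E_1\otimes E_2$ and $E_c=\bigoplus_{c_1+c_2=c}E_{1,c_1}\otimes E_{2,c_2}$. The filtrations $V^\infty$ and $V$ are the tensor product filtrations.*

*Proof.* The first assertion is clear from (2.2).

For any Brieskorn module $L$, the graded $\mathbb C[\theta]$-module $\mathrm{Gr}^{V^\infty}L$ is bounded below and torsion free, and its reduction modulo $\theta$ is $\mathrm{Gr}^{V^\infty}E$. Lift a homogeneous basis of the latter to elements $e_l\in L\cap V^\infty_{\alpha_l}$. Then the $e_l$ form a basis of $L$. For Laurent polynomials $g_l(\theta)$, the order of $\sum g_le_l$ for $V^\infty$ is $\max(\alpha_l+\deg g_l)$. We call such a basis *adapted*.

Take adapted bases of $L_1$ and $L_2$, and give each product of basis vectors the sum of their orders. The same formula then defines a filtration on $G_1\otimes G_2$. It satisfies (1.3.2), since $\partial t$ acts by the Leibniz rule. By uniqueness it is $V^\infty$, and the assertion for $V^\infty$ follows by reduction modulo $\theta$.

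In the same way, $\hat L_c$ has a basis $e_l$ for which the order of $\sum g_le_l$ is $\min(\beta_l+\mathrm{ord}_\theta\, g_l)$. We conclude using (1.4.1). ∎

Put $V^aE=\bigoplus_cV^aE_c$. For a subspace or a quotient $N$ of $E$, let $\deg_\infty N$ and $\deg_{\rm loc}N$ be the sums of the jumps of the filtrations induced on $N$ by $V^\infty$ and $V$. Both are additive in the sequence $0\to N\to E\to E/N\to0$. We call a subspace $N$, and also the quotient $E/N$, *graded* if $N=\bigoplus_c(N\cap E_c)$.

**2.4. Theorem.** *For every mixed Hodge module on $S$ and every graded subspace $N\subset E$,*
$$\deg_\infty N\ \ge\ \deg_{\rm loc}N, \tag{2.4.1}$$
*with equality for $N=E$.*

*Proof.* Let $e$ be the exterior product of an adapted basis of $L$. Then $te=g(\theta)e$ for a polynomial $g$. By (1.3.2), $g=\mathrm{const}+(\deg_\infty E)\,\theta$. Let $e'$ be the exterior product of adapted bases of the $\hat L_c$. By (1.4.1),
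$$te'=\bigl(\mathrm{const}+(\deg_{\rm loc}E)\,\theta+O(\theta^2)\bigr)e'.$$
The generators $e$ and $e'$ differ by a unit $h\in\mathbb C[[\theta]]$, and $[t,h]=\theta^2\,dh/d\theta$. So $\deg_\infty E=\deg_{\rm loc}E$.

It remains to show that $\deg_\infty Q\le\deg_{\rm loc}Q$ for a graded quotient $Q=\bigoplus Q_c$ of dimension $w>0$. Consider the linear form
$$\lambda:E^{\otimes w}\to\textstyle\bigwedge^wQ\simeq\mathbb C .$$
For the tensor product filtrations we have
$$\deg_\infty Q=\min\{a:\lambda(V^\infty_a)\ne0\},\qquad \deg_{\rm loc}Q=\max\{a:\lambda(V^a)\neq0\}. \tag{2.4.2}$$
Since $Q$ is graded, $\lambda$ factors through the generalized eigenspace of $t$ for the value $\gamma=\sum_cc\dim Q_c$.

Suppose $\deg_\infty Q>\deg_{\rm loc}Q$. Choose integers $r>0$ and $k$ with
$$r\deg_{\rm loc}Q<k<r\deg_\infty Q .$$
By (2.2–3), $E^{\otimes rw}$ is the space attached to the $rw$-th convolution power of $M$. The nonzero form $\lambda^{\otimes r}$ factors through $p_{r\gamma}$. By (2.4.2) it vanishes both on $V^\infty_k$ and on $V^k$. This contradicts (2.1). ∎

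## 3. Hermitian matrices

We use the following theorem of Totaro [24] and Klyachko [10]. Let $F_1,\dots,F_r$ be decreasing filtrations with rational jumps on a finite dimensional complex vector space. Assume that $\sum_\nu\deg_{F_\nu}N\le0$ for every subspace $N$, with equality for the whole space. Then there are Hermitian matrices $B_\nu$ with sum zero such that the eigenvalues of $B_\nu$ are the jumps of $F_\nu$. (The semistable case stated here follows from the stable one by taking Jordan–Hölder factors.)

**3.1. Lemma.** *Let $E=\bigoplus_cE_c$ be a finite dimensional vector space, with an increasing filtration $V^\infty$ on $E$ and a decreasing filtration $V$ on each $E_c$, all with rational jumps. Assume (2.4.1) for all graded subspaces, with equality for $E$. Then there is a Hermitian matrix whose eigenvalues are the jumps of $V^\infty$, and whose $c$-th diagonal block has as eigenvalues the jumps of $V$ on $E_c$.*

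*Proof.* Let $R$ be a large integer. Define decreasing filtrations on $E$ by
$$F_\infty^a=V^\infty_{-a-R},\qquad F_c^a=E\ \ (a\le0),\qquad F_c^a=V^{a-R}E_c\ \ (a>0).$$
For a subspace $N$, put $N'=\bigoplus_c(N\cap E_c)$. The sum of the degrees of $N$ for these filtrations is
$$\deg_{\rm loc}N'-\deg_\infty N-R\,(\dim N-\dim N').$$
If $N\ne N'$, this is negative because $R$ is large. If $N=N'$, it is nonpositive by hypothesis, and it vanishes for $N=E$.

So there are positive semidefinite Hermitian matrices $B_c$ with the following properties. The nonzero eigenvalues of $B_c$ are the jumps of $V$ on $E_c$, increased by $R$. The eigenvalues of $\sum_cB_c$ are the jumps of $V^\infty$, increased by $R$.

Write $B_c=P_cP_c^*$, where $P_c$ has $\dim E_c$ columns. Let $P$ be the square matrix formed by all these columns. Then $P^*P$ has the same eigenvalues as $PP^*=\sum_cB_c$, and its diagonal blocks are the $P_c^*P_c$. The matrix $P^*P-R\cdot\mathrm{Id}$ is the required one. ∎

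**3.2.** *Proof of Theorem* (0.1). Apply (2.4) and (3.1) to the reduced Gauss–Manin system, and use (1.6–7). The same argument applies to any mixed Hodge module on $S$, with the spectra defined in (1.5). ∎

**3.3.** In the local case, a restriction theorem takes the place of (2.1). For a holomorphic function $g$ on a complex manifold $Y$, Saito's microlocal $V$-filtration [20] defines coherent ideals $\tilde V^a(g)\subset\mathcal O_Y$ for $a\in\mathbb Q_{>0}$. They are among the higher multiplier ideals of [22]. We need three known facts.

(a) Let $y$ be an isolated critical point with $g(y)=0$. The image of $\tilde V^\bullet(g)$ in the Jacobian algebra at $y$ is the filtration $V$ induced by the Brieskorn lattice. Its jumps are the spectrum [8, Sect. 1].

(b) For a sum of isolated singularities in separate variables, this filtration $V$ is the tensor product filtration [21], [25].

(c) Let $H\subset Y$ be a smooth connected hypersurface with $g|_H\neq0$. Then $\tilde V^a(g|_H)\subset\tilde V^a(g)\cdot\mathcal O_H$. Equality holds if $H$ is transversal to a suitable Whitney stratification of $g^{-1}(0)$. See [22], and also [5].

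**3.4.** *Proof of Theorem* (0.2). After a ramified base change, the distinct critical values $c_1(s),\dots,c_r(s)$ of $f_s$ are holomorphic in $s$. The spectra $\mathrm{Sp}_{c_l(s)}$ are independent of small $s\ne0$, because the spectrum is constant in $\mu$-constant families [23].

The sums of the Jacobian algebras of $f_s$ are the fibers $E(s)$ of a vector bundle of rank $\mu$. For $s\neq0$ we have $E(s)=\bigoplus_lE_{c_l}(s)$, with the filtration $V$ of (3.3)(a) on each summand. Choose a frame $e_1,\dots,e_\mu$ such that $V^aE(0)$ is spanned by the $e_j(0)$ with $\alpha_j\ge a$, where the $\alpha_j$ form the spectrum of $f_0$. Define $V^\infty_aE(s)$ to be the span of the $e_j(s)$ with $\alpha_j\le a$.

By the symmetry of the spectra, $\deg_\infty E(s)=n\mu/2=\deg_{\rm loc}E(s)$. By (3.1), it is enough to find one small $s\ne0$ such that $\deg_\infty Q\le\deg_{\rm loc}Q$ for all graded quotients $Q$ of $E(s)$.

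For nonnegative integers $w_1,\dots,w_r$ with sum $w\in[1,\mu]$, consider the function
$$g(x^{(1)},\dots,x^{(w)},s)=\sum_{j=1}^wf_s(x^{(j)})-\sum_{l=1}^rw_lc_l(s).$$
Equality holds in (3.3)(c) for the slices $s=\mathrm{const}$, outside a countable set of values of $s$. Choose nonzero $s_\nu\to0$ avoiding these sets for all the finitely many $g$.

Suppose that each $E(s_\nu)$ has a graded quotient $Q_\nu$ with $\deg_\infty Q_\nu>\deg_{\rm loc}Q_\nu$. Passing to a subsequence, we may assume that the dimensions $w_l$ of its summands and the numbers $\delta_\infty=\deg_\infty Q_\nu$ and $\delta_{\rm loc}=\deg_{\rm loc}Q_\nu$ are independent of $\nu$. We may also assume that $Q_\nu$ converges to a quotient $Q$ of $E(0)$. Let $\lambda_\nu$ and $\lambda$ be the corresponding linear forms on the $w$-th tensor powers, normalized so that $\lambda_\nu\to\lambda$.

Choose $\xi=e_{j_1}\otimes\dots\otimes e_{j_w}$ with $\lambda(\xi(0))\neq0$, and put $a=\alpha_{j_1}+\dots+\alpha_{j_w}$. For large $\nu$ we have $\lambda_\nu(\xi(s_\nu))\ne0$. By (2.4.2),
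$$a\ge\delta_\infty>\delta_{\rm loc}.$$
On the other hand, $\xi(0)\in V^a(E(0)^{\otimes w})$. By (3.3), there is a germ $h\in\tilde V^a(g)$ at the origin whose restriction to $s=0$ represents $\xi(0)$. It defines a holomorphic section $h(s)$ of $E(s)^{\otimes w}$.

By the choice of $s_\nu$ and (3.3), the components of $h(s_\nu)$ at the critical points lying on $g=0$ belong to $V^a$. The form $\lambda_\nu$ factors through these components, and it vanishes on $V^a$ since $a>\delta_{\rm loc}$. Hence $\lambda_\nu(h(s_\nu))=0$ for large $\nu$. In the limit we get $\lambda(\xi(0))=0$, a contradiction. ∎

**3.5.** *Proof of Corollary* (0.3). Let $A$ be the Hermitian matrix. Assertion (i) is Cauchy's interlacing theorem. After diagonalizing the diagonal blocks, (ii) is Schur's inequality. See [9] for both.

For (iii), put $B=A-\alpha_1\mathrm{Id}\ge0$ and $b_\nu=\beta_{c_\nu,j_\nu}-\alpha_1$. Let $x=\sum x_\nu$, where $x_\nu$ lies in the span of the first $j_\nu$ eigenvectors of the block $c_\nu$. Then
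$$\langle Bx,x\rangle^{1/2}\le\sum_\nu\langle Bx_\nu,x_\nu\rangle^{1/2}\le\sum_\nu b_\nu^{1/2}\|x_\nu\|\le\Bigl(\sum_\nu b_\nu\Bigr)^{1/2}\|x\| .$$
These $x$ form a space of dimension $j_1+\dots+j_r$, and the minimax principle gives (iii). ∎

## 4. Number of critical values

**4.1. Proposition.** *With the notation of (1.5), assume $E\ne0$. Let $\alpha=\min\mathrm{Sp}_\infty(M)$ and $\beta=\min\bigcup_c\mathrm{Sp}_c(M)$. Then the minimal polynomial of $t$ on $E$ has degree at least $1+2(\beta-\alpha)$.*

*If each $\mathrm{Sp}_c(M)$ lies in an open interval of length one, then there are at least $1+2(\beta-\alpha)$ values $c\in S$ with $E_c\neq0$.*

*Proof.* Take a nonzero $e\in V^\infty_\alpha E$, and let $r$ be the dimension of $N=\mathbb C[t]e$. This subspace is graded, and $r$ is at most the degree of the minimal polynomial. It has the basis $e,te,\dots,t^{r-1}e$, with $t^le\in V^\infty_{\alpha+l}$. By (2.4),
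$$r\beta\le\deg_{\rm loc}N\le\deg_\infty N\le r\alpha+\frac{r(r-1)}2 .$$
This proves the first assertion. Under the hypothesis of the second, $t-c$ vanishes on $E_c$ by (1.5.1), so the minimal polynomial has simple roots. ∎

**4.2.** *Proof of Theorem* (0.4). The polynomial $f$ is tame, and its spectrum at infinity is the spectrum of its leading form [13], [15]. So $\alpha=n/d$. All the local exponents equal $n/2$, and (4.1) gives the bound $n+1-2n/d$. This exceeds $n$ when $d>2n$.

Let $T_d$ be the Chebyshev polynomial of degree $d\ge3$. Its critical points are nondegenerate, and its critical values are $\pm1$. Hence $T_d(x_1)+\dots+T_d(x_n)$ satisfies the hypotheses, and has exactly the $n+1$ critical values $-n,-n+2,\dots,n$. ∎

**4.3.** *Proof of Theorem* (0.5). The Gauss–Manin system of $f$ in degree $0$ is a pure Hodge module on $\mathbb P^1$, and is semisimple [18]. Write it as $\mathcal C\oplus\mathcal M$, where $\mathcal C$ is constant and $\mathcal M$ has no constant factor. By the global invariant cycle theorem, the fiber of $\mathcal C$ is the image of $H^{n-1}(X)$ in $H^{n-1}(Y)$. So the hypothesis gives $F_q\mathcal M\ne0$. Since $\mathbb P^1$ is simply connected, $\mathcal M$ has a singular point. This is a critical value of $f$, and we place it at $\infty$.

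For each $c\in\mathbb P^1$, the spectrum $\mathrm{Sp}_c(\mathcal M)$ is contained in the union of the spectra of the critical points of $f$. These lie in the open interval $\bigl(\frac{n-1}2,\frac{n+1}2\bigr)$ for simple critical points, and equal $n/2$ for nondegenerate ones. Under either hypothesis of the theorem, they are all at least $q+1$. By (1.6)(i) and (1.1.1), we get $F_q\mathrm{Gr}^a_{V_c}\mathcal M=0$ for $a<1$. Thus
$$F_q\mathcal M\subset V^1_c\mathcal M\qquad\text{for all }c\in\mathbb P^1. \tag{4.3.1}$$
In particular, $F_q\mathcal M$ is torsion free.

Let $k\le q$ be the smallest integer with $F_k\mathcal M\neq0$. Then $\Omega^1_{\mathbb P^1}\otimes F_k\mathcal M$ is the lowest step of the filtered de Rham complex. By (1.1.3), its $H^1$ injects into the top de Rham cohomology of $\mathcal M$. The latter vanishes, since $\mathcal M$ has no constant quotient. So $F_k\mathcal M$ is a direct sum of line bundles of positive degree, and it has a nonzero section $s$ vanishing at $\infty$.

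Let $M=\Gamma(S,\mathcal M)$. By (4.3.1) at $\infty$, we have $s\in F_kM\cap V_0M$. The map $\iota$ is injective, since $M$ has no constant submodule. Hence $\theta^k\iota(s)$ is a nonzero element of $L\cap V^\infty_k$. Expressing it in an adapted basis, we find $\alpha\le k\le q$.

Now (4.1) applies, with $\beta>(n-1)/2$. The number of critical values in $S$ is strictly greater than $1+(n-1)-2q=p-q+1$. Counting the fiber over $\infty$, we get at least $p-q+3$ singular fibers. ∎

**4.4.** *Remark.* Theorem (2.4) also contains the semicontinuity on unit intervals. Consider the map $V^\infty_aE\to E_c/V^{>a}E_c$, and let $K_a$ be its kernel. The map is surjective, by (2.4) for the one-dimensional quotients of $E_c$. We have $K_a\cap E_c=0$, by (2.4) for the lines in $E_c$. So $t-c$ maps $K_a$ injectively into $K_{a+1}$. Comparing dimensions gives
$$\#\bigl(\mathrm{Sp}_c\cap(a,a+1]\bigr)\le\#\bigl(\mathrm{Sp}_\infty\cap(a,a+1]\bigr).$$

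**4.5.** *Examples.* (i) Let $f=x^3-3x$. Then $\mathrm{Sp}_{\pm2}=\{1/2\}$ and $\mathrm{Sp}_\infty=\{1/3,2/3\}$. The matrix has diagonal entries $1/2$ and off-diagonal entries $1/6$.

(ii) Let $f=x^2y^2+2xy+x$, see [6, 3.8]. The general fiber is a rational curve with three punctures. There is a node on $X_0$, and one vanishing cycle at infinity for $c=-1$, with monodromy $-1$. We get $\mathrm{Sp}_0=\{1\}$, $\mathrm{Sp}_{-1}=\{1/2\}$ and $\mathrm{Sp}_\infty=\{1/2,1\}$. The matrix is diagonal.

(iii) Consider the numerical data of a splitting of $A_{29}$ into $E_8$ on one level, two points $E_6$ on a second level, and nine nodes on other levels. Take $n=2$ and write each exponent as $\frac12+\frac x{30}$. The values of $x$ are:

- $1,2,\dots,29$ for $A_{29}$;
- $1,7,11,13,17,19,23,29$ for $E_8$;
- $\frac52,10,\frac{25}2,\frac{35}2,20,\frac{55}2$ for $E_6$;
- $15$ for a node.

Each level satisfies the semicontinuity on unit intervals, and the union satisfies (0.3)(ii). Now apply (0.3)(iii) with $j_1=1$ on the first level and $j_2=2$ on the second. It requires $0+\frac32\ge2$, which is false. This splitting is also excluded by the corank. The example serves only to show that (0.3)(iii) is independent of the other conditions.
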